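\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{construction}[thm]{Construction}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\ft}{\mathrm{ft}}
\newcommand{\bd}{\mathrm{b}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\map}{\mathrm{map}}
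\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\LMod}{\mathrm{LMod}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{The Tate diagonal and differential operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, for every non-trivial finite group $G$, the $\infty$-category of bounded finite type spectra with $G$-action modulo those induced from proper subgroups. It vanishes unless $G$ is an elementary abelian $p$-group. In that case the Tate diagonal identifies it with the $\infty$-category of perfect $D$-modules on the cone over Drinfeld's half space, with coefficients in $\pi$-finite $p$-torsion spectra, and the proper Tate construction becomes the de Rham functor. We deduce a version of the theorems of Lin and Adams--Gunawardena--Miller with twisted coefficients. As an application we show that certain limits of Thom spectra over $BG$ are sums of spheres, counted by the Cartier operator of a Kummer cover.
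\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $G$ be a non-trivial finite group. A spectrum $X$ with $G$-action has a proper Tate construction $X^{\varphi G}$, obtained from $X^{hG}$ by killing everything that is induced from proper subgroups. For $G=C_p$ this is the usual Tate construction. By a theorem of Nikolaus \cite[Corollary 6.9]{N16}, every exact lax symmetric monoidal endofunctor of spectra receives exactly one multiplicative transformation from the identity. This produces the Tate diagonal
$$
\Delta\colon Y\to (Y^{\otimes G})^{\varphi G}.
$$
The generalized Segal conjecture, now a theorem \cite{NS,BR,N26}, says that $\Delta$ is a $p$-completion if $G$ is a $p$-group and $Y$ is bounded below.

Proper Tate constructions are the mapping spectra of a stable $\infty$-category, the quotient of spectra with $G$-action by the induced ones. The Segal conjecture computes the maps in this category from the sphere to a tensor power, and it is silent about all other objects. In this paper we ask for the category itself: how much of it does the Tate diagonal see, and what else is there?\\

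To make this precise, let $\Sp_\bd$ be the $\infty$-category of spectra whose total homotopy is finitely generated. We define the \emph{Tate category} $\calT_G$ as the idempotent completion of the quotient of $\Sp_\bd^{BG}$ by the objects induced from proper subgroups. It is zero unless $G$ is an elementary abelian $p$-group $V$, say of rank $r$. Let $\Omega$ be the complement of all rational hyperplanes through the origin in affine $r$-space over $\Fp$, that is, the cone over Drinfeld's half space. If one uses chain complexes over $\Fp$ in place of spectra, the quotient is governed by the ring of functions on $\Omega$. This is the open stratum in Quillen's stratification of group cohomology. Our main result says that over the sphere functions have to be replaced by differential operators: there is an equivalence
\begin{equation}\label{one}
\calT_V\ \simeq\ \calD(\Omega)
\end{equation}
with the $\infty$-category of perfect $D$-modules on $\Omega$ with coefficients in $\pi$-finite $p$-torsion spectra (Theorem \ref{main}). Here $D$ is Grothendieck's ring of differential operators, including divided powers. The right hand side involves no group actions. It is built from polynomial rings over the sphere and from non-equivariant spectra (Definition \ref{defD}). In more detail we prove the following.
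\begin{itemize}
\item
Let $A$ be the Steenrod algebra and let $K$ be $H^*(BV;\Fp)$ with the Euler classes of all non-trivial characters inverted. The algebra generated by $K$ and $A$ splits as a tensor product
$$
K\rtimes A\ \cong\ \Diff(K)\otimes A
$$
of the differential operators on $K$ and a second copy of the Steenrod algebra, which is embedded by the Tate diagonal (Theorem \ref{algebra}).
\item
This splitting lifts to ring spectra and gives \eqref{one}. The proper Tate construction corresponds to the de Rham functor (Theorem \ref{main}). We obtain a classification of all exact functors $\Sp_\bd^{BV}\to\Sp$ that vanish on induced objects (Corollary \ref{functors}).
\item
For an arbitrary finite group, the $\infty$-category of $\pi$-finite $p$-torsion spectra with $G$-action has a finite filtration. All layers above the free one are described by differential operators and Weyl groups (Corollary \ref{strata}).
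\end{itemize}
In particular every bounded below finite type spectrum $X$ with $V$-action has an associated $D$-module. We show that its de Rham cohomology, if bounded below, is dual to the homology of the $p$-completed limit
$$
\Gamma(X)=\lim_n\big((S^{-n\rho}\otimes X)_{hV}\big)^\wedge_p ,
$$
where $\rho$ is the reduced regular representation (Theorem \ref{homology}). For $V=C_p$ this limit is $\Sigma^{-1}X^{tC_p}$. Its computation for $X=\bS$ is the computational heart of the Segal conjecture, and from our point of view it is the case of the constant $D$-module. Other $D$-modules bring in arithmetic. For the Thom spectrum of a stable vector bundle over $BV$ the limit is a finite sum of spheres, and their number is computed by a Cartier operator (Theorem \ref{thom}). For $V=C_2\times C_2$ we find one bundle which gives a sphere because the Klein quartic is ordinary at $2$, and another which gives zero because the Fermat cubic is supersingular (Example \ref{klein}).

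\subsection*{Relation to other work}
The spectrum $\Gamma(\bS)$ was computed by Lin and Gunawardena for $C_p$ and by Adams, Gunawardena and Miller in general, see \cite{LDMA,AGM,CMP}. This is the input for Carlsson's proof of the Segal conjecture \cite{Car}. The extension to tensor powers is due to Lun{\o}e-Nielsen--Rognes \cite{LNR}, Nikolaus--Scholze \cite{NS}, Bergsaker--Rognes \cite{BR} and Nikolaus \cite{N26}, who also reports independent proofs by Subramanian and by Yang. The algebraic result behind this line of work is the theorem of \cite{AGM} that the Singer construction does not change $\Tor$ over $A$. Proposition \ref{tor} gives a formula for these $\Tor$-groups for all $K\rtimes A$-modules. We use neither that theorem nor any form of the Segal conjecture.

Quotients by induced objects with coefficients in spectra were studied by Krause \cite{Kra}. Steenrod operations have long been viewed as differential operators, for instance by Adams--Wilkerson \cite{AW} and Wood \cite{Wood}. The polynomials in Lemma \ref{polys} go back to M\`ui \cite{Mui}. The idea that a power operation is an isogeny, and that the Nishida relations are conjugation by it, appears in work of Ando \cite{Ando} and Bisson--Joyal \cite{BJ}. Our definition of $\calD(\Omega)$ imitates the description of $D$-modules by Frobenius descent \cite{Gie,Smi}. To our knowledge the splitting of $K\rtimes A$ and the equivalence \eqref{one} are new, even for $V=C_p$.

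%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Tate categories and the norm functor}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Our terminology for $\infty$-categories and ring spectra is that of \cite{HA}. We write $\map$ for mapping spectra and do not distinguish an abelian group from its Eilenberg--MacLane spectrum. Gradings are cohomological, so $\pi^n=\pi_{-n}$, and all graded algebra follows the Koszul sign rule. Homology and cohomology have coefficients in $\Fp$. We consider the thick subcategories
$$
\Sp_\pi\subseteq\Sp_\bd\subseteq\Sp_\ft\subseteq \Sp .
$$
Here $\Sp_\ft$ consists of the bounded below spectra with finitely generated homotopy groups, $\Sp_\bd$ of the bounded ones among them, and $\Sp_\pi$ of those whose total homotopy is a finite $p$-group.

Let $G\neq 1$ be finite with reduced real regular representation $\rho$. The proper Tate construction is
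$$
X^{\varphi G}=\colim_n\,(S^{n\rho}\otimes X)^{hG},
$$
where the colimit is formed along the inclusion $S^0\to S^\rho$. By an \emph{induced} object we always mean one that is induced from a proper subgroup.

\begin{definition}
For a thick subcategory $\calC\subseteq\Sp_\ft$ let $\calC^{\varphi G}$ be the idempotent completion of the Verdier quotient of $\calC^{BG}$ by the thick subcategory $\calJ$ generated by the induced objects. The \emph{Tate category} of $G$ is $\calT_G=\Sp_\bd^{\varphi G}$.
\end{definition}

\begin{lemma}\label{maps}
The mapping spectrum from $X$ to $Z$ in $\calC^{\varphi G}$ is $\map_\Sp(X,Z)^{\varphi G}$.
\end{lemma}
\begin{proof}
The unit sphere of $n\rho$ has only proper isotropy, so the cofibre of $Z\to S^{n\rho}\otimes Z$ lies in $\calJ$. The map $S^0\to S^\rho$ is null on proper subgroups, so the ind-object $\colim_n S^{n\rho}\otimes Z$ is right orthogonal to $\calJ$. It is therefore the localization of $Z$ away from $\calJ$ in $\Ind(\calC^{BG})$. Maps into this localization compute maps in the quotient \cite[Theorem I.3.3]{NS}.
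\end{proof}

The induced objects generate a tensor ideal, so $\Sp_\ft^{\varphi G}$ is stably symmetric monoidal \cite[Theorem I.3.6]{NS}. By the lemma it contains $\calT_G$ as a thick subcategory.

\begin{proposition}\label{generator}
The $\infty$-category $\calT_G$ is zero unless $G$ is an elementary abelian $p$-group for some $p$. In that case it is generated, as a thick subcategory, by $\Fp$ with trivial action. In particular it agrees with $\Sp_\pi^{\varphi G}$.
\end{proposition}
\begin{proof}
By Postnikov towers, $\calT_G$ is generated by finitely generated $\bZ[G]$-modules $L$. For a proper subgroup $H$, multiplication by $[G:H]$ on $L$ factors through $G/H_+\otimes L$ and thus vanishes in $\calT_G$. So $\calT_G=0$ unless $G$ is a $p$-group. For a $p$-group we see that $L$ is a retract of the cofibre of $p\colon L\to L$, which is built from finitely many shifts of $\Fp$. If $G$ is not elementary abelian, the Euler class of $\rho$ vanishes on all elementary abelian subgroups. It is then nilpotent by Quillen's theorem \cite{Qui}, so that $\Fp$ is zero in $\calT_G$.
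\end{proof}

From now on $V$ is an elementary abelian $p$-group of rank $r\geq1$. For odd $p$ we put $d=2$ and write $H^*(BC_p)=\Fp[t]\otimes\Lambda[s]$ with $|t|=2$ and $|s|=1$. For $p=2$ we put $d=1$ and write $H^*(BC_2)=\mathbb F_2[t]$ with $|t|=1$. \emph{For $p=2$, everything below that concerns $s$ is to be omitted.} A homomorphism $v\colon V\to C_p$ gives classes $t_v,s_v\in H^*(BV)$. We choose a basis of $\Hom(V,C_p)$ with classes $t_i,s_i$ and set
$$
e=\prod_{v\neq0}t_v,\qquad \calO=\Fp[t_1,\dots,t_r][e^{-1}],\qquad K=H^*(BV)[e^{-1}]=\calO\otimes\Lambda[s_1,\dots,s_r].
$$
Thus $\calO$ is the ring of functions on $\Omega$. Inverting $e$ is the same as inverting the Euler class of $\rho$. For $X\in\Sp_\ft^{BV}$ the Thom isomorphism therefore gives
$$
M(X):=\pi^*\map_{\Sp_\ft^{\varphi V}}(X,\Fp)=H^*(X_{hV})[e^{-1}].
$$
These groups have $K$-bilinear cross products, and they are left modules over the endomorphism ring
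$$
R:=M(\Fp)=K\otimes A .
$$
The Steenrod algebra $A\subseteq R$ satisfies the Cartan formula for cross products. In particular $R$ is the smash product $K\rtimes A$.

\begin{construction}\label{norm}
The \emph{norm functor}
$$
N\colon\Sp_\ft\to\Sp_\ft^{\varphi V},\qquad Y\mapsto Y^{\otimes V}
$$
is symmetric monoidal. It is also exact, as in \cite[Proposition III.1.1]{NS}. Indeed, a cofibre sequence $Y'\to Y\to Y''$ gives a filtration of $NY$ with outer layers $NY'$ and $NY''$. The other layers are sums of objects induced from stabilizers of non-empty proper subsets of $V$. The effect of $N$ on mapping spectra out of $\bS$ is a transformation $Y\to(Y^{\otimes V})^{\varphi V}$ which preserves the unit. By the stable Yoneda lemma \cite[Section 6]{N16} it is the Tate diagonal.

Let $\mu\colon N\Fp\to\Fp$ be the multiplication, which is a map of commutative algebras. Since $N$ is exact, the formula $P(y)=\mu\circ N(y)$ defines a natural map
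$$
P\colon H^*(Y)\to M(NY)
$$
which is additive and preserves degrees. It satisfies $P(1)=1$ and $P(y\times y')=P(y)\times P(y')$.
\end{construction}

\begin{lemma}\label{kuenneth}
For $X\in\Sp_\ft^{BV}$ and $Y\in\Sp_\ft$ the map
$$
M(X)\otimes H^*(Y)\to M(X\otimes NY),\qquad x\otimes y\mapsto x\times P(y)
$$
is an isomorphism.
\end{lemma}
\begin{proof}
A homogeneous basis $(y_i)$ of $H^*(Y)$ gives a splitting $\Fp\otimes Y\simeq\bigoplus_i\Sigma^{n_i}\Fp$. The spectrum $\Fp\otimes NY$ is the $V$-fold tensor power of this over $\Fp$. It is the sum of the diagonal terms $N(S^{n_i})\otimes\Fp$ and of induced terms, and only finitely many terms contribute in each degree. After tensoring with $X$, the Borel cohomology of the induced terms is killed by the Euler class of $\rho$. The projection to the $i$-th diagonal term represents $P(y_i)$ up to a unit of $K$. The claim now follows from the Thom isomorphism.
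\end{proof}

Let $W$ be a space of finite type. Restricting $P$ along the diagonal $BV\times W\to (W^V)_{hV}$ gives a natural ring homomorphism
$$
\St\colon H^*(W)\to K\otimes H^*(W).
$$
We call a polynomial in $t$ \emph{additive} if it involves only the monomials $t^{p^i}$.

\begin{lemma}\label{polys}
For $W=BC_p$ we have $\St(t)=\psi(t)$ and $\St(s)=s-\ell(t)$, where $\psi$ and $\ell$ are additive polynomials over $K$ and $\psi$ has linear coefficient $1$. Moreover $\psi(t_v)=0$ and $\ell(t_v)=s_v$ for all $v$.
\end{lemma}
\begin{proof}
By naturality $\St(t)$ and $\St(s)$ are primitive, hence $K$-linear combinations of $s$ and the $t^{p^i}$. For odd $p$ the class $t$ comes from $\mathbb{CP}^\infty$, so $\St(t)$ does not involve $s$.

On finite pointed spaces, the diagonal $\Sigma^\infty W\to N\Sigma^\infty W$ is a transformation between functors to $\Sp_\ft^{\varphi V}$ which preserve finite colimits. It is the identity for $W=S^0$. So $\St$ fixes the fundamental class of every sphere. Restriction to the bottom cells of $BC_p$ and $\mathbb{CP}^\infty$ gives the two coefficients equal to $1$.

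Finally, $\St$ factors through restriction along the diagonal subgroup $C_p\times V\subseteq C_p^V\rtimes V$. Conjugation by $v\in C_p^V$ acts on this subgroup by $(c,w)\mapsto(c+v(w),w)$. So the image of $\St$ is invariant under the substitution $t\mapsto t+t_v$, $s\mapsto s+s_v$. This is the last claim.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Steenrod operations and differential operators}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section we determine the structure of the ring $R$. Let $\calO_m\subseteq\calO$ be the subring of $p^m$-th powers. Both $\calO$ and $K$ are finite free over $\calO_m$, and we put
$$
D=\bigcup_m\End_{\calO_m}(\calO),\qquad \Diff_m=\End_{\calO_m}(K),\qquad \Diff(K)=\bigcup_m\Diff_m .
$$
The ring $D$ is the ring of differential operators on $\Omega$, see \cite{Smi}. We have $\Diff(K)=D$ for $p=2$. For odd $p$ the ring $\Diff(K)$ is a graded matrix algebra of size $2^r$ over $D$.

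By Lemma \ref{kuenneth} we have $M(N\Fp)=K\otimes A$. This is a left $R$-module and, by functoriality of $N$, a right $A$-module. The right action is right multiplication on the second factor. By the Cartan formula, a Steenrod operation of degree less than $p^m$ commutes with $\calO_m$ in $R$. So the left action defines a map of rings under $K$
$$
\Theta\colon R\to\bigcup_m\End_{\calO_m\otimes A^\op}(K\otimes A)=\Diff(K)\otimes A .
$$

\begin{thm}\label{algebra}
The map $\Theta\colon K\rtimes A\to\Diff(K)\otimes A$ is an isomorphism.
\end{thm}

Both sides are rings of distributions on formal schemes over $K$, and we will prove the theorem by comparing points. A \emph{test algebra} is a graded commutative ring $\Lambda$ together with a graded ring map $j\colon K\to\Lambda$. We attach two sets to it.
\begin{enumerate}
\item
$\Aut(\Lambda)\subseteq\Lambda\otimes A$ is the set of grouplike elements of degree $0$. These are the multiplicative stable operations $H^*(-)\to\Lambda\otimes H^*(-)$. Equivalently, they are the ring maps from the dual Steenrod algebra $A_*$ to $\Lambda$ which vanish in almost all degrees. By Milnor's theorem \cite{Mil} an element $f$ is uniquely specified by
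$$
f(t)=f_0(t)=t+\sum_{i\geq1}\xi_it^{p^i},\qquad f(s)=s+f_1(t)=s+\sum_{i\geq0}\tau_it^{p^i}.
$$
The $\xi_i,\tau_i\in\Lambda$ are arbitrary nilpotent elements of the appropriate degrees, almost all of them zero.
\item
$J(\Lambda)\subseteq\bigcup_m\Hom_{\calO_m}(K,\Lambda)=\Lambda\otimes_K\Diff(K)$ is the set of graded ring maps $j'\colon K\to\Lambda$ which agree with $j$ on some $\calO_m$. Equivalently, $j'$ agrees with $j$ modulo nilpotent elements.
\end{enumerate}
As an element of $\Lambda\otimes A=\Lambda\otimes_KR$, every $f\in\Aut(\Lambda)$ defines a map $M\to\Lambda\otimes_KM$ for every left $R$-module $M$. For $M=K$ this is a ring map $j_f\colon K\to\Lambda$ with
\begin{equation}\label{points}
j_f(t_v)=f_0(jt_v),\qquad j_f(s_v)=js_v+f_1(jt_v).
\end{equation}
So $j_f\in J(\Lambda)$. For $M=M(N\Fp)$ we obtain an element $g_f:=f(\mu)\in\Lambda\otimes A$. By the Cartan formula $f(x\mu)=j_f(x)g_f$ for $x\in K$. In other words
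\begin{equation}\label{theta}
(\Lambda\otimes_K\Theta)(f)=j_f\otimes g_f .
\end{equation}
For a polynomial $q$ over $K$ we denote by $q^j$ the result of applying $j$ to its coefficients.

\begin{lemma}\label{equations}
The element $g=g_f$ lies in $\Aut(\Lambda)$ and satisfies $f(Py)=P(gy)$ for all $Y\in\Sp_\ft$ and $y\in H^*(Y)$. With $j'=j_f$ we have
\begin{equation}\label{conj}
\psi^{j'}\circ f_0=g_0\circ\psi^j,\qquad f_1-\ell^{j'}\circ f_0=g_1\circ\psi^j-\ell^j .
\end{equation}
\end{lemma}
\begin{proof}
We extend $P$ linearly over $\Lambda$. The formula $f(Py)=P(gy)$ holds for the identity of $\Fp$ by the definition of $g$, and then for all $y$ by naturality. Since $f$ and $P$ are multiplicative we get $P(g(y\times y'))=P(gy\times gy')$ and $P(g1)=1$. By Lemma \ref{kuenneth} the map $P\colon\Lambda\otimes H^*(Y)\to\Lambda\otimes_KM(NY)$ is bijective. So $g$ is multiplicative.

Restriction to the diagonal gives $f(\St\, y)=\St(gy)$ for $y\in H^*(BC_p)$. On the left, $f$ acts as a ring map which is $j'$ on $K$. By Lemma \ref{polys}, the cases $y=t$ and $y=s$ are the two equations \eqref{conj}.
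\end{proof}

\begin{lemma}\label{bijection}
The map $\Aut(\Lambda)\to J(\Lambda)\times\Aut(\Lambda)$, $f\mapsto(j_f,g_f)$ is bijective.
\end{lemma}
\begin{proof}
Fix $(j',g)$. We first show that \eqref{conj} has exactly one solution $f\in\Aut(\Lambda)$. This proves injectivity. With $f_0=t+h$ the first equation reads
$$
\psi^{j'}\circ h=q,\qquad\text{where } q=g_0\circ\psi^j-\psi^{j'}.
$$
The polynomial $q$ is additive, has nilpotent coefficients and has no linear term. The polynomial $\psi^{j'}$ has linear coefficient $1$, so it has a composition inverse $\sum c_it^{p^i}$ as a power series. The only solution is $h=\sum c_iq^{p^i}$. This sum is finite since $q$ is nilpotent. It is homogeneous and additive, with nilpotent coefficients and no linear term. The second equation now determines $f_1$. It is an additive polynomial whose coefficients have odd degree and are therefore nilpotent.

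For surjectivity we check that this $f$ has $j_f=j'$ and $g_f=g$. By Lemma \ref{polys} and the first equation, both $f_0(jt_v)$ and $j't_v$ are roots of $\psi^{j'}$. Their difference $z$ is a nilpotent root. As $\psi^{j'}(z)$ is $z$ times a unit, we get $z=0$. Evaluating the second equation at $jt_v$ now gives $f_1(jt_v)=j's_v-js_v$. So $j_f=j'$ by \eqref{points}. Then $g$ and $g_f$ both satisfy \eqref{conj} for the same $f$ and $j'$. They agree because $\psi^j$ is invertible as a power series.
\end{proof}

\begin{proof}[Proof of Theorem \ref{algebra}]
Let $\Lambda_n$ be the tensor product of $K$ with the quotient of $A_*$ by the elements of homological degree greater than $n$. In terms of maps of test algebras we have
$$
\Aut(\Lambda)=\colim_n\Hom(\Lambda_n,\Lambda),\qquad J(\Lambda)=\colim_m\Hom(K\otimes_{\calO_m}K,\Lambda).
$$
The bijection of Lemma \ref{bijection} is natural in $\Lambda$. So it comes from an isomorphism between the pro-systems of $K$-algebras $(\Lambda_n)_n$ and $(\Lambda_n\otimes_{\calO_m}K)_{m,n}$. All terms are finite free over $K$, and the colimits of their $K$-linear duals are $R$ and $\Diff(K)\otimes A$. By dualizing we obtain a $K$-linear isomorphism $\Theta'\colon R\to\Diff(K)\otimes A$ which sends every $f\in\Aut(\Lambda)$ to $j_f\otimes g_f$. By \eqref{theta} the same holds for $\Theta$. Now expand the universal elements $f\in\Lambda_n\otimes_KR$ in a $K$-basis of $\Lambda_n$. As $n$ varies their coefficients span $R$ over $K$, so $\Theta=\Theta'$.
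\end{proof}

\begin{example}
For $V=C_2$ we have $K=\mathbb F_2[t_1^{\pm1}]$ and $\psi(t)=t+t^2/t_1$. Write $\partial=d/dt_1$. Solving \eqref{conj} to first order gives
$$
\Theta(\mathrm{Sq}^1)=t_1^2\partial\otimes1,\qquad \Theta(Q_1)=t_1^4\partial\otimes1+t_1^2\otimes\mathrm{Sq}^1 ,
$$
where $Q_1$ is the Milnor primitive. So the second copy of $\mathrm{Sq}^1$ is the element $\mathrm{Sq}^1+t_1^{-2}Q_1$ of $R$.
\end{example}

From now on we identify $R$ with $\Diff(K)\otimes A$. We write $A^\varphi\subseteq R$ for the second tensor factor, to distinguish it from the subalgebra $A$ of ordinary Steenrod operations.

\begin{corollary}\label{action}
Under the isomorphism $M(X\otimes NY)\cong M(X)\otimes H^*(Y)$, the ring $\Diff(K)$ acts on the first factor only and the Hopf algebra $A^\varphi$ acts diagonally.
\end{corollary}
\begin{proof}
By Lemma \ref{equations} we have $f(x\times Py)=f(x)\times P(g_fy)$. Apply this to those $f$ with $g_f=1$ and to those with $j_f=j$, and compare coefficients in the universal cases.
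\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Spectral \texorpdfstring{$D$}{D}-modules}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We now lift Theorem \ref{algebra} to ring spectra. The ring $\End_{\calO_m}(\calO)$ is Morita equivalent to $\calO_m$. Hence the category of perfect right $D$-modules is the colimit of
$$
\Perf(\calO_0)\to\Perf(\calO_1)\to\Perf(\calO_2)\to\cdots
$$
along restriction of scalars. The de Rham functor $-\otimes_D\calO$ corresponds to the functor which forgets the module structure. This description makes sense over the sphere.

The $\infty$-category $\Sp_\pi$ is generated by $\Fp$. So it is the $\infty$-category of perfect right modules over the $\bE_1$-ring $\bA=\End_\Sp(\Fp)$, which has $\pi^*\bA=A$. The inclusion into $\Sp$ is the functor $-\otimes_\bA\Fp$.

\begin{construction}
Let $\bS[t_i^{p^m}]$ be the free $\bE_1$-ring on a class in $\pi^{dp^m}$ and put
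$$
S_m=\bS[t_1^{p^m}]\otimes\dots\otimes\bS[t_r^{p^m}].
$$
Sending generators to $p$-th powers in each factor gives $\bE_1$-maps $S_{m+1}\to S_m$. The element $e^{p^m}$ is central in the homotopy ring of $S_m\otimes\bA^\op$. By \cite[Section 7.2.3]{HA} we can form the localization
$$
E_m=(S_m\otimes\bA^\op)[e^{-p^m}],\qquad \pi^*E_m=\calO_m\otimes A^\op .
$$
Its left modules are those left $S_m\otimes\bA^\op$-modules on which $e^{p^m}$ acts invertibly. Restriction of scalars makes $E_m$ a finite free $E_{m+1}$-module. So it induces a functor $\Perf(E_m)\to\Perf(E_{m+1})$ between perfect left modules.
\end{construction}

\begin{definition}\label{defD}
The $\infty$-category of \emph{perfect $D$-modules on $\Omega$ with coefficients in $\Sp_\pi$} is
$$
\calD(\Omega)=\colim_m\Perf(E_m).
$$
The \emph{de Rham functor} $\calD(\Omega)\to\Sp$ passes to the underlying right $\bA$-module and applies $-\otimes_\bA\Fp$.
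\end{definition}

\begin{remark}
The $\infty$-category $\calD(\Omega)$ is idempotent complete and generated by $E_0$. So it is the $\infty$-category of perfect right modules over
$$
\bD=\colim_m\End_{E_m}(E_0)\simeq\colim_m\big(\End_{S_m}(S_0)\otimes\bA\big)[e^{-p^m}],\qquad\pi^*\bD=D\otimes A .
$$
Up to the localization, $\bD$ is an untwisted tensor product of $\bA$ with a ring of differential operators over the sphere.
\end{remark}

Since $\Fp^{\varphi V}$ is an $\bE_\infty$-ring, the classes $t_i$ determine $\bE_1$-maps
$$
S_0\to\Fp^{\varphi V}\to\End_{\calT_V}(\Fp).
$$
They make $\Fp$ a left $S_m$-module in $\Ind(\calT_V)$ for every $m$. Let $\calT_m\subseteq\LMod_{S_m}(\Ind\calT_V)$ be the thick subcategory generated by this module. The next lemma says that everything in $\calT_V$ becomes linear over $S_m$ for large $m$, in an essentially unique way.

\begin{lemma}\label{smooth}
The forgetful functors induce an equivalence $\colim_m\calT_m\to\calT_V$.
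\end{lemma}
\begin{proof}
Both sides are idempotent complete and, by Proposition \ref{generator}, generated by $\Fp$. Put $\mathcal R=\End_{\calT_V}(\Fp)$. The endomorphism spectrum $\mathcal R_m$ of $\Fp$ in $\calT_m$ is the spectrum of $S_m$-bimodule maps $S_m\to\mathcal R$. We have to show that $\colim_m\mathcal R_m\to\mathcal R$ is an equivalence.

For a free $\bE_1$-ring $\bS[y]$, the fibre of the multiplication $\bS[y]\otimes\bS[y]\to\bS[y]$ is the free bimodule on $y\otimes1-1\otimes y$. The map $\bS[y^p]\to\bS[y]$ induces a map of these fibre sequences. The fibre injects into $\bS[y]\otimes\bS[y]$ on homotopy groups, so the map on fibres is described by
$$
y^p\otimes1-1\otimes y^p=\sum_{a+b=p-1}y^a(y\otimes1-1\otimes y)y^b .
$$
We tensor these resolutions for the $r$ variables and map into $\mathcal R$. This exhibits $\mathcal R_m$ as the total fibre of an $r$-cube, compatibly in $m$. The vertex at a subset $I\subseteq\{1,\dots,r\}$ is a shift of $\mathcal R$. For $I=\emptyset$ the transition map from $m$ to $m+1$ is the identity. In general it acts on $\pi^*\mathcal R=R$, up to sign, as the composite over $i\in I$ of the maps
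$$
x\mapsto\sum_{a+b=p-1}t_i^{ap^m}\,x\,t_i^{bp^m}.
$$
Since $p=0$ in $R$, such a map kills $x$ if $x$ commutes with $\calO_m$. Any $x$ at stage $m$ commutes with $\calO_{m'}$ for some $m'\geq m$. So does its image at stage $m'$, which therefore dies at stage $m'+1$. Hence all vertices with $I\neq\emptyset$ vanish in the colimit, and the claim follows.
\end{proof}

\begin{thm}\label{main}
There is an equivalence of stable $\infty$-categories $\calT_V\simeq\calD(\Omega)$ under which the proper Tate construction $(-)^{\varphi V}$ corresponds to the de Rham functor.
\end{thm}
\begin{proof}
Since $N$ is exact, $\bA$ acts on the object $N\Fp$ of $\Sp_\ft^{\varphi V}$. We obtain an exact functor
$$
h(Z)=\map_{\Sp_\ft^{\varphi V}}(N\Fp,Z)
$$
from $\calT_V$ to right $\bA$-modules. Its colimit preserving extension to $\Ind(\calT_V)$ is $\Sp$-linear. It therefore induces functors
$$
h_m\colon\LMod_{S_m}(\Ind\calT_V)\to\LMod_{S_m\otimes\bA^\op}
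$$
which commute with restriction of scalars. The module $B=h_m(\Fp)$ has $\pi^*B=M(N\Fp)=K\otimes A$, which is finite free over $\pi^*E_m$. So $B$ is a non-zero finite free $E_m$-module, and $h_m$ takes $\calT_m$ to $\Perf(E_m)$. Using Lemma \ref{smooth} we get an exact functor
$$
\calT_V\simeq\colim_m\calT_m\to\colim_m\Perf(E_m)=\calD(\Omega).
$$
It sends the generator $\Fp$ to the generator $B$. On the homotopy of their endomorphism rings it induces the map
$$
R\to\colim_m\pi^*\End_{E_m}(B)=\bigcup_m\End_{\calO_m\otimes A^\op}(K\otimes A)
$$
given by the action of $R$ on $\pi^*B$. This is $\Theta$, which is bijective by Theorem \ref{algebra}. So the functor is an equivalence.

The Tate diagonal $\Fp=\map(\bS,\Fp)\to\map(\bS,N\Fp)$ is a map of left $\bA$-modules. Together with composition it gives a natural map
$$
h(Z)\otimes_\bA\Fp\to\map(\bS,Z)=Z^{\varphi V}.
$$
For $Z=\Fp$ the module $h(Z)$ is free over $\bA$ on $K\cdot\mu$, and the map induces the identity of $K$ on homotopy. So it is an equivalence for all $Z\in\calT_V$. Its source is the de Rham functor applied to the image of $Z$.
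\end{proof}

\begin{corollary}\label{functors}
The $\infty$-category of exact functors $\Sp_\bd^{BV}\to\Sp$ which vanish on induced objects is equivalent to the $\infty$-category of left $\bD$-modules.
\end{corollary}
\begin{proof}
Such functors are the same as exact functors on $\calT_V\simeq\calD(\Omega)$, that is, on perfect right $\bD$-modules.
\end{proof}

\begin{corollary}
For every $m$, the object $\Fp\in\calT_V$ is a direct sum of at least $p^{rm}$ shifts of a single non-zero object.
\end{corollary}
\begin{proof}
The module $B$ is free over $E_m$, and its rank is the rank of $K$ over $\calO_m$.
\end{proof}

\begin{remark}
With coefficients in chain complexes over $\Fp$, the endomorphism ring of the trivial module has homotopy $K$. So there the trivial module is indecomposable. For $V=C_2$ the corollary is reminiscent of the splittings over finite subalgebras of $A$ that are used in \cite{LDMA}.
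\end{remark}

Now let $G$ be any finite group. Let $\calC_r\subseteq\Sp_\pi^{BG}$ be the thick subcategory generated by the objects $G/V_+\otimes\Fp$, where $V$ runs through the elementary abelian $p$-subgroups of rank at most $r$.

\begin{corollary}\label{strata}
The filtration $\calC_0\subseteq\calC_1\subseteq\cdots$ of $\Sp_\pi^{BG}$ is finite and exhaustive. For $r\geq1$ the idempotent completion of $\calC_r/\calC_{r-1}$ is a product over the conjugacy classes of elementary abelian $p$-subgroups $V$ of rank $r$. The factor for $V$ consists of the perfect modules over an $\bE_1$-ring whose homotopy is the skew group ring
$$
\big(\Diff(K)\otimes A\big)\rtimes N_G(V)/V .
$$
\end{corollary}
\begin{proof}
If $G$ is an elementary abelian $p$-group, possibly trivial, then $\Fp$ generates $\Sp_\pi^{BG}$. Otherwise $\Sp_\pi^{\varphi G}=0$ by the proof of Proposition \ref{generator}, so $\Sp_\pi^{BG}$ is generated by induced objects. The first claim follows by induction on $|G|$.

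Let $V$ have rank $r$. By the double coset formula, restriction to $V$ takes $\calC_{r-1}$ into the thick subcategory $\calJ\subseteq\Sp_\pi^{BV}$ generated by the induced objects. Induction takes $\calJ$ into $\calC_{r-1}$. So the adjunction descends to the quotients. For $V'$ of rank $r$, the restriction of $G/V'_+\otimes\Fp$ to $\calT_V$ is a sum of copies of $\Fp$ indexed by $(G/V')^V$. This set is empty unless $V'$ is conjugate to $V$, and it is $N_G(V)/V$ for $V'=V$. So non-conjugate generators are orthogonal, and the endomorphisms of $G/V_+\otimes\Fp$ have homotopy $R\rtimes N_G(V)/V$. Now apply Theorem \ref{algebra}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The homology of Tate constructions}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We turn to objects $X\in\Sp_\ft^{BV}$, which need not be bounded above, and study
$$
\Gamma(X)=\lim_n\big((S^{-n\rho}\otimes X)_{hV}\big)^\wedge_p .
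$$
For $V=C_p$ this is $\Sigma^{-1}X^{tC_p}$. We use the following result of Caruso--May--Priddy \cite{CMP}, in the form of \cite[Proposition 2.2]{LNR}. For a tower $(Y_n)$ of bounded below spectra with homology of finite type, there is a spectral sequence with $E_2$-term $\Ext_A(\colim_nH^*(Y_n),\Fp)$ which converges strongly to the homotopy of the $p$-completed limit. In our case it reads
\begin{equation}\label{adams}
\Ext_A^{i,j}(M(X),\Fp)\Longrightarrow\pi_{j-i}\Gamma(X).
\end{equation}

\begin{definition}
Let $\omega$ be the right $R$-module $\Fp\otimes_AR$, formed using the ordinary Steenrod operations $A\subseteq R$. The \emph{de Rham cohomology} of a left $R$-module $M$ is the $A^\varphi$-module
$$
\dR(M)=\omega\otimes_{\Diff(K)}M .
$$
We abbreviate $\dR(X)=\dR(M(X))$.
\end{definition}

Since the antipode of $A$ is bijective, the multiplication $A\otimes K\to R$ is an isomorphism. So $R$ is free as a left $A$-module, and $x\mapsto1\otimes x$ identifies $K$ with $\omega$ as a right $K$-module. In Lemma \ref{trace} we will see that $\omega$ is the module of top degree forms, which justifies the terminology.

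\begin{proposition}\label{tor}
The functor $\dR$ is exact, and for every left $R$-module $M$ there is a natural isomorphism
$$
\Tor^A_*(\Fp,M)\cong\Tor^{A^\varphi}_*(\Fp,\dR(M)).
$$
\end{proposition}
\begin{proof}
Put $\omega_m=\omega\otimes_{\Diff_m}K$. By Morita theory $\omega\cong\omega_m\otimes_{\calO_m}\Hom_{\calO_m}(K,\calO_m)$ as right $\Diff_m$-modules. As $\omega$ and $K$ are free of the same rank over $\calO_m$, the module $\omega_m$ is projective of rank one. So $\omega$ is projective over $\Diff_m$, with endomorphism ring $\calO_m$. It follows that $\omega$ is flat over $\Diff(K)$, with endomorphism ring $\bigcap_m\calO_m=\Fp$. In particular $A^\varphi$ acts on $\omega$ through the augmentation.

If $F$ is a free resolution of the right $A^\varphi$-module $\Fp$, then $\omega\otimes F$ is therefore a flat resolution of $\omega$ over $R=\Diff(K)\otimes A^\varphi$. So $\Tor^A_*(\Fp,M)=\Tor_*^R(\omega,M)$ is the homology of $F\otimes_{A^\varphi}\dR(M)$.
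\end{proof}

\begin{thm}\label{homology}
Let $X\in\Sp_\ft^{BV}$ and assume that $\dR(X)$ vanishes in degrees less than $c$. Then $\Gamma(X)$ is $c$-connective and
$$
H_n(\Gamma(X))\cong\Hom(\dR(X)^n,\Fp).
$$
Moreover $\Gamma(X)\otimes Y\simeq\Gamma(X\otimes Y^{\otimes V})$ for every $Y\in\Sp_\ft$.
\end{thm}
\begin{proof}
The functor $\Gamma$ is exact. It kills induced objects, since for these the maps in the tower are null. So $F(Y)=\Gamma(X\otimes NY)$ is an exact functor $\Sp_\ft\to\Sp$. The groups $\Ext_A(M,\Fp)$ are dual to $\Tor^A(\Fp,M)$. By Proposition \ref{tor} and Corollary \ref{action}, the spectral sequence \eqref{adams} thus takes the form
$$
\Ext^{i,j}_{A^\varphi}\big(\dR(X)\otimes H^*(Y),\Fp\big)\Longrightarrow\pi_{j-i}F(Y).
$$
If $Y$ is $n$-connective, the $E_2$-term vanishes for $j-i<n+c$. So $F(Y)$ is $(n+c)$-connective.

On finite spectra the exact functor $F$ is naturally equivalent to $F(\bS)\otimes-$. Every $Y\in\Sp_\ft$ is the colimit of finite skeleta, and by the connectivity estimate $F$ preserves this colimit. Hence $\Gamma(X)\otimes Y\simeq F(Y)$. Finally take $Y=\Fp$. The module $\dR(X)\otimes A$ with the diagonal action is free on $\dR(X)$. So the spectral sequence is concentrated in $i=0$, and it identifies $\pi_*F(\Fp)=H_*(\Gamma(X))$ with the dual of $\dR(X)$.
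\end{proof}

Note that the theorem computes the actual homology of the limit. The continuous homology of the tower is the dual of $M(X)$, which is usually much larger.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Thom spectra and Cartier operators}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

To compute with Theorem \ref{homology} we need to make $\omega$ explicit. The monomials in the $s_i$ and $t_i$ with exponents less than $p^m$ form a basis of $K$ over $\calO_m$. Let $\Tr_m\colon K\to\calO_m$ be the coefficient of the top monomial
$$
b_m=s_1\cdots s_r\,(t_1\cdots t_r)^{p^m-1}.
$$

\begin{lemma}\label{trace}
Identify $\omega$ with $K$. Then $x\otimes y\mapsto\Tr_m(xy)$ defines an isomorphism $\omega\otimes_{\Diff_m}K\to\calO_m$.
\end{lemma}
\begin{proof}
Expand the elements of $\calO$ in the field $\Fp((t_1))\cdots((t_r))$. Let $\res\colon K\to\Fp$ be the coefficient of $s_1\cdots s_r/(t_1\cdots t_r)$. We claim that $\res(\theta x)=0$ for every $\theta\in A$ of positive degree.

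For a Laurent monomial $x$ the Cartan formula reduces this to $r=1$. The image of the Bockstein for odd $p$ does not involve $s$. For the $i$-th reduced power or square, the relevant coefficient is $\binom{-1-i(p-1)}{i}=\pm\binom{ip}{i}$, which is divisible by $p$. A general $x$ has the form $e^{-p^n}y$, where $y$ is a polynomial and $p^n>|\theta|$. The operation $\theta$ commutes with $e^{-p^n}$ and with every monomial in its expansion. So the claim follows from the case of monomials.

Thus $\res$ is defined on $\Fp\otimes_AK=\omega\otimes_RK$. This means that $\res((x\cdot\delta)y)=\res(x\,\delta(y))$ for $x\in\omega$, $\delta\in R$ and $y\in K$. Now $\res(z)=\res(\Tr_m(z)b_m)$, and the functional $u\mapsto\res(ub_m)$ vanishes on no non-zero ideal of $\calO_m$. For $\delta\in\Diff_m$ we replace $y$ by $uy$ with $u\in\calO_m$ and conclude that $\Tr_m((x\cdot\delta)y)=\Tr_m(x\,\delta(y))$. So the map is well defined. It is surjective, and its source is projective of rank one by the proof of Proposition \ref{tor}. Hence it is bijective.
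\end{proof}

For $v\neq0$ let $L_v$ be the associated line bundle over $BV$, real for $p=2$ and complex for odd $p$. The reduced real or complex $K$-theory of $BV$ is a pro-$p$-group. So for any $p$-adic integers $a_v$ we have a stable bundle of rank zero
$$
\xi=\sum_{v\neq0}a_v(L_v-1),
$$
where $1$ is the trivial line. In general it does not come from a virtual representation. It defines an object $S^\xi\in\Sp_\ft^{BV}$ with underlying spectrum $\bS$, and $\Gamma(S^\xi)$ is the $p$-completed limit of the Thom spectra $BV^{\xi-n\rho}$. We expand $a_v=\sum_ma_{v,m}p^m$ with digits $0\leq a_{v,m}<p$ and put
$$
|a|=\sum_va_v\in\bZ_p,\qquad F_m=\prod_vt_v^{a_{v,m}}\in\calO .
$$
Let $\kappa\colon\calO\to\calO$ be the Cartier operator on top degree forms. Explicitly, $\kappa(z)^p$ is the coefficient of $(t_1\cdots t_r)^{p-1}$ when $z$ is written in the monomial basis over $\calO_1$.

\begin{thm}\label{thom}
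The $\Fp$-vector space
\begin{equation}\label{cartier}
\colim\big(\calO\xrightarrow{\kappa(F_0\,\cdot)}\calO\xrightarrow{\kappa(F_1\,\cdot)}\calO\xrightarrow{\kappa(F_2\,\cdot)}\cdots\big)
\end{equation}
has finite dimension $n(\xi)$, and $n(\xi)=0$ unless $|a|\in\bZ$. The spectrum $\Gamma(S^\xi)$ is a sum of $n(\xi)$ copies of the $p$-complete sphere of dimension $-r-d|a|$.
\end{thm}
\begin{proof}
We first identify \eqref{cartier} with $\dR(S^\xi)$. We have $M(S^\xi)=K\cdot U$ for the Thom class $U$ in degree $0$. An element $f\in\Aut(\Lambda)$ acts by
$$
f(U)=\prod_v\big(j_f(t_v)/j(t_v)\big)^{a_v}\,U .
$$
The $p$-adic powers make sense because $j_f(t_v)/j(t_v)-1$ is nilpotent. For integers $a_v$ this is the usual formula for Thom classes. The general case follows because $\xi$ agrees with its integer approximations on any given skeleton of $BV$.

Let $a_v^{(m)}=\sum_{i<m}a_{v,i}p^i$ and $U_m=U\cdot\prod_vt_v^{-a_v^{(m)}}$. If $j_f=j$ on $\calO_m$, then $f(U_m)=U_m$. So $x\mapsto xU_m$ is an isomorphism of $\Diff_m$-modules $K\to M(S^\xi)$. By Lemma \ref{trace} the map $x\otimes U_m\mapsto\Tr_m(x)^{1/p^m}$ is an isomorphism
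$$
\omega\otimes_{\Diff_m}M(S^\xi)\to\calO .
$$
We have $U_m=F_m^{p^m}U_{m+1}$ and $\Tr_{m+1}(x)^{1/p^{m+1}}=\kappa(\Tr_m(x)^{1/p^m})$. So the transition map from $m$ to $m+1$ is $z\mapsto\kappa(F_mz)$, and the colimit over $m$ is \eqref{cartier}.

Next we determine the grading. If $z\in\calO$ is homogeneous of polynomial degree $k$, then the corresponding class $z^{p^m}b_m\otimes U_m$ at stage $m$ has cohomological degree
$$
d\Big(p^m(k+r)-\sum_va_v^{(m)}\Big)-r .
$$
A non-zero class of degree $n$ in the colimit is represented at all large stages. So the integer $(n+r)/d$ is congruent to $-|a|$ modulo every power of $p$. Hence $|a|\in\bZ$ and $n=-r-d|a|$.

Finiteness follows from the contracting property of $\kappa$, as in \cite{And}. The map $\kappa$ preserves polynomials and satisfies $\kappa(y^pz)=y\kappa(z)$. So a transition map improves a denominator $e^{l}$ to $e^{\lceil l/p\rceil}$. It also replaces $k+r$ by $(k+r+\deg F_m)/p$, and $\deg F_m\leq(p-1)|V|$. So every element eventually lies in the finite dimensional space of those $z$ for which $ez$ is a polynomial and $\deg z\leq|V|$. This bounds $n(\xi)$.

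By Theorem \ref{homology} the $p$-complete spectrum $\Gamma(S^\xi)$ is now bounded below, with homology of dimension $n(\xi)$ in the single degree $-r-d|a|$. The Hurewicz and Whitehead theorems finish the proof.
\end{proof}

\begin{corollary}
Let $q=p^n$ and $a_v=c_v/(1-q)$ with integers $0\leq c_v<q$, and put $F=\prod_vt_v^{c_v}$. Then $n(\xi)$ is the stable rank of the $n$-th power of the Cartier operator of the Kummer cover $y^{q-1}=F$ of $\Omega$, acting on the forms $z\,y^{-1}dt_1\cdots dt_r$ with $z\in\calO$.
\end{corollary}
\begin{proof}
The digits of the $a_v$ have period $n$, and the composite of the first $n$ maps in \eqref{cartier} is $z\mapsto\kappa^n(Fz)$. Since $y^{-1}=Fy^{-q}$, this is the stated operator.
\end{proof}

\begin{example}\label{klein}
For $V=C_p$ and $\xi=0$ the colimit \eqref{cartier} is spanned by $t_1^{-1}$. So $\bS^{tC_p}$ is the $p$-complete sphere, which is the theorem of Lin and Gunawardena.

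Now let $V=C_2\times C_2$, with Euler classes $t_1$, $t_2$ and $t_3=t_1+t_2$. In each case below every $a_v$ has infinitely many digits $1$. A simple pole along $t_v$ is cancelled by such a digit and never returns. So we may compute \eqref{cartier} with polynomials, whose degree we denote by $k$.
\begin{enumerate}
\item
Let $a=(\frac17,\frac27,\frac47)$. For large $m$, $F_m$ is a product of two of the three $t_v$. The transition maps halve $k$, and $\kappa(F_m)=1$. So $\Gamma(S^\xi)$ is the $2$-complete sphere of dimension $-3$.
\item
Let $a=(-\frac17,-\frac27,-\frac47)$. Every $F_m$ is linear, so $k$ is replaced by $(k-1)/2$. Hence $\Gamma(S^\xi)=0$.
\item
Let $a=(\frac13,\frac13,\frac13)$. For large $m$, $F_m$ alternates between $t_1t_2t_3$ and $1$. Two steps replace $k$ by $(k-3)/4$, so again $\Gamma(S^\xi)=0$.
\end{enumerate}
The curve $y^7=t_1t_2^2t_3^4$ behind the first two cases is the Klein quartic. It is ordinary at $2$, and only one of the two conjugate characters occurs in its holomorphic differentials. The curve $y^3=t_1t_2t_3$ behind the third case is a form of the Fermat cubic, which is supersingular at $2$.
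\end{example}

\begin{remark}
Two questions remain open here. As a thick subcategory of $\Sp_\ft^{\varphi V}$, the Tate category is a stable $\infty$-operad in the sense of \cite{N16}. We have only proved an equivalence of the underlying $\infty$-categories, since the rings $S_m$ are not commutative. Secondly, Theorem \ref{main} concerns bounded spectra. A finite spectrum with $V$-action has a $D$-module $M(X)$ which is finitely generated over $\calO$, but we do not determine which $D$-modules arise in this way.
\end{remark}

\end{document}
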